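\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\partname}{Chapter}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{equation}(\theequation)\ \textit{#1}\ }
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frM}{\mathfrak{M}}
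\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\uA}{\underline{A}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{\textbf{The singularities of the loop Grassmannian:\\
$K$-theory and the Du Bois complex}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Fishel, Grojnowski and Teleman showed that the loop Grassmannian $X$
of a simple, simply connected group $G$, although homogeneous, is not locally
a union of manifolds. We find the complete obstruction. A subvariety of the
big cell, or an analytic germ in $X$, lies on a smooth subvariety if and only
if certain classes in Bass's group $NK_1$ vanish, one for each exponent of $G$.
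All values of these classes occur. In rank at least two, this computes the nil
part of the unstable $K_1$ of $G$ over every commutative $\bC$-algebra, with no
condition on dimension. We also compute the Du Bois cohomology of the big cell.
It is a free algebra over the K\"ahler forms, and the extra generators account
for the correction factor in the affine Gindikin--Karpelevich formula.
\end{abstract}

\section*{Introduction}
The loop Grassmannian $X$ is a reduced, formally smooth union of projective
varieties, with a transitive group action. Fishel, Grojnowski and Teleman
\cite{FGT} deduced from their strong Macdonald theorem that its Dolbeault
cohomology is larger than its singular cohomology. They concluded that no
analytic neighbourhood in $X$ is an increasing union of manifolds, and left open
the problem of explaining this geometrically. Their argument is global and goes
by contradiction. It does not say which subvarieties of $X$ fail to lie on
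smooth ones, or how far the Du Bois complex of $X$ is from its de Rham complex.
We answer these two questions, in two independent chapters.

Chapter I shows that the singularities come from the failure of homotopy
invariance in algebraic $K$-theory. A subvariety $\Spec R$ of the big cell of
$X$ is the same as a suitable polynomial loop $g\in G(R[z])$. Representations
of $G$ turn $g$ into classes in $NK_1(R)$, a group which vanishes for regular
rings. Non-zero classes therefore keep the subvariety off every smooth one. Our
main result is the converse (Theorems \ref{A} and \ref{B}). The obstructions
reduce to one class of Adams weight $m+1$ for each exponent $m$ of $G$. These
classes can be prescribed arbitrarily, and when they vanish, the subvariety lies
on an affine space inside $X$. In particular, some cuspidal curves in $X$ lie on
no smooth subvariety.

The difficulty is that $G$ is fixed while $\dim R$ is arbitrary, so stability
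theorems do not apply. We thicken $\Spec R[z]$ to a regular \textit{henselian
disc}, on which motivic homotopy theory is available. Cohomology with finite
coefficients cannot distinguish this disc from its centre (Theorem \ref{rigid}).
The Postnikov towers of Asok, Bachmann and Hopkins \cite{ABH} then allow us to
replace $BG$ by its rationalisation, which depends only on the exponents.

Chapter II computes the Du Bois cohomology of the big cell (Theorem \ref{C}).
Each Dolbeault generator of \cite{FGT} which violates Hodge decomposition gives
one local Du Bois generator, one degree lower, and there are no others. The
proof compares two kinds of differential forms on a smooth quotient stack of
$X$, where they must agree.

\section*{Definitions and Notation}
Algebras are commutative and defined over $\bC$.

\para{The group.} $G$ is simple and simply connected, of rank $\ell$, with
exponents $m_1,\dots,m_\ell$, and $d_i:=m_i+1$. Root subgroups are written
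$x_\alpha$. Since traces of powers span the invariant polynomials on the Lie
algebra, we can fix representations $\rho_1,\dots,\rho_\ell$ for which the
polynomials $\mathrm{Tr}\,\rho_i(\xi)^{d_i}$ generate the invariants. For
$\SL_n$, we take every $\rho_i$ to be the standard representation.

\para{The big cell.} Set $X:=G((z^{-1}))/G[[z^{-1}]]$; our $z$ is the inverse
of the variable in \cite{FGT}. The ind-group
\[
U(R):=\{g\in G(R[z])\mid g(0)=1\}
\]
is identified with its open orbit through the base-point, the \textit{big cell},
whose translates cover $X$. The ind-scheme $X$ is reduced \cite{LS}, so it is
the union of an increasing sequence of Schubert varieties $X_a$. Put
$U_a:=U\cap X_a$. Scaling $z$ gives a $\bC^\times$-action, and the coefficients
of $z^n$ are functions of \textit{weight} $n$ on $U$.

\para{Nil groups.} $NK_1(R)$ is the kernel of the map $K_1(R[z])\to K_1(R)$
given by $z=0$. It vanishes when $R$ is regular and Noetherian. In general it is
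a $\bQ$-vector space, the sum of its Adams eigenspaces $NK_1^{(d)}(R)$.
Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW} computed these in terms of
cdh cohomology:
\begin{equation}\label{chww}
NK_1^{(m+1)}(R)\cong z\bQ[z]\otimes_\bQ
\begin{cases}
\mathrm{coker}\bigl(\Omega^1_{R/\bQ}\to H^0_\cdh(R;\Omega^1_{/\bQ})\bigr), & m=1,\\
H^{m-1}_\cdh(R;\Omega^m_{/\bQ}), & m\ge2.
\end{cases}
\end{equation}

\para{Motivic spaces.} A motivic space is an $\bA^1$-invariant Nisnevich sheaf
of spaces on smooth varieties, and $BG$ is the motivic localisation of the
Nisnevich classifying space. We write $\SH(Y)$ for the category of
$\bP^1$-spectra over $Y$, and use its six operations and continuity as in
\cite{CD}. The value of a motivic space or spectrum on a filtered limit of
smooth affine varieties is the colimit of its values.

\part{The obstruction to smoothness}
\section{Statements}
\para{Background.} For $\ell\ge2$, the unstable $K_1$ of a ring $A$ is the
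quotient $K_1^G(A)$ of $G(A)$ by the \textit{elementary} subgroup, generated by
the $x_\alpha(A)$. If $R$ is regular, then $K_1^G(R[z])=K_1^G(R)$. This is due
to Suslin \cite{Su1} for $\SL_n$; see Stavrova \cite{St} for general $G$. For
singular $R$ and $G=\SL_n$, with $n$ large compared to $\dim R$, stability
reduces the difference between the two groups to \eqref{chww}. Below the stable
range, Rao and Sharma \cite{RS} showed that $K_1^{\SL_n}(R[z])$ is abelian for
local $R$. We determine the difference for all $G$ and $R$.

\para{The obstruction classes.} For $g\in U(R)$, let $\kappa_i(g)$ be the
component of Adams weight $d_i$ in the class of the matrix $\rho_i(g)$. This
defines a homomorphism, natural in $R$,
\[
\kappa=(\kappa_1,\dots,\kappa_\ell):\ U(R)\longrightarrow
\bigoplus_{i=1}^\ell NK_1^{(m_i+1)}(R).
\]

\begin{maintheorem}\label{A}
For every $\bC$-algebra $R$, the map $\kappa$ is surjective, and the following
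conditions on $g\in U(R)$ are equivalent:
\begin{enumerate}\itemsep0ex
\item[(i)] $\kappa(g)=0$;
\item[(ii)] $g$ lifts to $U(R')$, for every surjection $R'\to R$;
\item[(iii)] $g$ comes from $U(R')$, for some map $R'\to R$ with $R'$ regular
and Noetherian.
\end{enumerate}
If $\ell\ge2$, they hold if and only if $g$ is elementary. In that case,
\[
\ker\bigl(K_1^G(R[z])\to K_1^G(R)\bigr)\cong
\bigoplus\nolimits_i NK_1^{(m_i+1)}(R).
\]
\end{maintheorem}

\para{Geometric form.} Let $Y$ be a closed subscheme of some $U_a$, or the germ
of an analytic subspace of $U_a$. The inclusion is an element of $U(\cO(Y))$,
and we call its class $\kappa(Y)$. Any germ in $X$ can be translated into $U$.

\begin{maintheorem}\label{B}\hfill
\begin{enumerate}\itemsep0ex
\item[(i)] A closed subscheme $Y\subset U_a$ lies on a smooth closed subvariety
of $U$ if and only if $\kappa(Y)=0$. It then lies on one isomorphic to an affine
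space.
\item[(ii)] An analytic germ $Y$ in $U_a$ lies on the germ of a complex manifold
in some $U_b$ if and only if $\kappa(Y)=0$.
\item[(iii)] Every affine scheme of finite type has a closed embedding in $U$
with any prescribed value of $\kappa$.
\end{enumerate}
\end{maintheorem}

\begin{remark}\label{examples}
(i) If $Y$ is finite, the groups \eqref{chww} vanish. This agrees with the
formal smoothness of $X$.

(ii) Let $R=\bC\{u^2,u^3\}$ be the cusp. Normalisation does not change its cdh
cohomology, so the cokernel in \eqref{chww} is
$\Omega^1_{\bC\{u\}/R}=\bC\,du\ne0$. Theorem \ref{A} gives a map from the cusp
to $X$ which factors through no manifold. This re-proves the singularity
theorem \cite[Theorem 5.4]{FGT}, and shows that curves detect it.

(iii) For $n\ge3$, a matrix in $\SL_n(R[z])$ which equals $1$ at $z=0$ and is
stably elementary is already elementary, whatever the dimension of $R$.
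\end{remark}

\section{Proof of the geometric form}
We first deduce Theorem \ref{B} from Theorem \ref{A}. Embed $G$ in a special
linear group. An element of $U(R)$ defines a closed embedding of $\Spec R$ when
its coefficients generate $R$.

\begin{lemma}\label{embed}
Let $g\in U(R)$ have degree less than $M$, and let $r_1,\dots,r_N\in R$. The
subalgebra generated by the coefficients of
$g':=g\cdot x_\alpha\bigl(\sum_j r_jz^{jM}\bigr)$ contains the $r_j$ and the
coefficients of $g$. Moreover, $\kappa(g')=\kappa(g)$.
\end{lemma}
\begin{proof}
Since $g'\equiv g$ modulo $z^M$, the subalgebra contains the coefficients of
$g$. It then contains those of $g^{-1}g'$, and hence the $r_j$. The factor
$x_\alpha(\cdots)$ comes from a polynomial ring, so $\kappa$ kills it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The vanishing of $\kappa(Y)$ is necessary in (i) and (ii), because $NK_1$
vanishes for regular rings.

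For sufficiency in (i), write $\cO(Y)=P/I$ with $P=\bC[x_1,\dots,x_N]$, and lift
the inclusion to $g\in U(P)$. The coefficients of $g$ generate $P/I$, so
$x_j=h_j+r_j$, where $h_j$ is a polynomial in these coefficients and $r_j\in I$.
The element $g'$ of the lemma is then a closed embedding $\bA^N\to U$ which
extends the inclusion of $Y$.

For (ii), write $\cO(Y)$ as a quotient of $\bC\{x_1,\dots,x_N\}$, where $N$ is
the embedding dimension. A lift of the inclusion is a holomorphic map from
$(\bC^N,0)$ to some $U_b$. Its differential agrees with that of the inclusion of
$Y$, so it is an embedding.

For (iii), choose $g$ with the given class, and apply the lemma with algebra
generators $r_j$.
\end{proof}

\section{Rigidity on the henselian disc}
Connective $K$-theory can be recovered from smooth algebras by means of
henselian pairs, as observed by Bhatt and Lurie \cite[Appendix A]{EHKSY}.
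Henselisations also serve as tubular neighbourhoods in Levine's work \cite{Le}.
We use the same device unstably. The proof in this section rests on the
divisibility of Jacobians, as does Suslin's rigidity theorem \cite{Su2}.

\para{The disc.}\label{disc}
Let $R=P/I$, with $P=\bC[x_1,\dots,x_N]$. Let $H$ be the spectrum of the
henselisation of $P$ along $I$, and $D$ that of $P[z]$ along $I[z]$. Both are
Noetherian, and are limits of smooth affine varieties of dimension at most
$N+1$. There is a projection $p:D\to H$, with a section $s$ given by $z=0$. We
can write $D=\lim D_\alpha$, with $D_\alpha$ affine and \'etale over $\bA^1_H$.
Each $p_\alpha:D_\alpha\to H$ is a smooth affine curve with a section.

\begin{theorem}\label{rigid}
For every $E\in\SH(\bC)$, the homotopy groups of the fibre of
$s^*:E(D)\to E(H)$ are $\bQ$-vector spaces.
\end{theorem}

Fix a prime $r$ and a point $x\in H$, with residue field $K$. Let $C_\alpha$ be
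the fibre of $D_\alpha$ at $x$, and let $C=\lim C_\alpha$.

\begin{lemma}\label{acyclic}
The geometric fibre $C_{\bar K}$ has the \'etale cohomology of a point, with
coefficients in $\Lambda=\bZ/r$.
\end{lemma}
\begin{proof}
Let $H'$ be the normalisation in $\bar K$ of the closure of $x$. Let
$D'=D\times_HH'$, and let $S'\subset H'$ be cut out by $I$. As $H'\to H$ is
integral, $(H',S')$ and $(D',\bA^1_{S'})$ are henselian pairs.

Let $j:\Spec\bar K\to H'$ be the generic point. The strict local rings of $H'$
are normal domains with fraction field $\bar K$, so $Rj_*\Lambda=\Lambda$. By
smooth base change and passage to the limit, the same holds for
$C_{\bar K}\to D'$. Therefore,
\[
H^*(C_{\bar K})=H^*(D')=H^*(\bA^1_{S'})=H^*(S')=H^*(H')=H^*(\Spec\bar K).
\]
The second and fourth equalities are Gabber's theorem \cite{Ga}, that the two
members of an affine henselian pair have the same torsion \'etale cohomology.
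The third is homotopy invariance.
\end{proof}

The pointed curves $C_\alpha$ have dualisable suspension spectra. Write
$C_\alpha^\vee\in\SH(K)$ for the duals.

\begin{lemma}\label{theta}
The spectrum $\Theta:=\colim_\alpha C_\alpha^\vee/r$ is zero.
\end{lemma}
\begin{proof}
Since $C$ is connected, replacing each $C_\alpha$ by the component of its
base-point does not change the pro-system. We may thus assume the $C_\alpha$
geometrically connected.

We first show that the motive of $\Theta$ vanishes. The reduced motive of the
affine curve $C_\alpha$ is its generalised Jacobian $J_\alpha$, a semi-abelian
variety, viewed as a sheaf with transfers \cite[Theorem 3.1]{SV}. The group
$J_\alpha[r](\bar K)$ is dual to $H^1(C_{\alpha,\bar K};\bZ/r)$. By Lemma
\ref{acyclic}, each $\alpha$ has a $\beta$ for which $J_\beta\to J_\alpha$ kills
$J_\beta[r]$. This map is then $r$ times a homomorphism. So $r$ acts invertibly
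on the colimit of the dual motives, as claimed.

Now use Bachmann's conservativity theorem \cite{Ba}: over a field of
characteristic zero and finite $2$-cohomological dimension, a connective
spectrum with zero motive is zero, provided that some $\bP^1$-suspension of it
is effective. Our $K$ has transcendence degree at most $N$ over $\bC$, so its
cohomological dimension is finite. If $\bar C_\alpha$ is the smooth completion
of $C_\alpha$, with boundary $Z_\alpha$, purity and duality give a cofibre
sequence
\[
\Sigma^\infty Z_{\alpha+}\longrightarrow
\mathrm{Th}_{\bar C_\alpha}(\cO-T_{\bar C_\alpha})\longrightarrow
\Sigma^{2,1}(C_{\alpha+})^\vee .
\]
The first two terms are connective and effective. So are the third, its summand
$\Sigma^{2,1}C_\alpha^\vee$, and hence $\Sigma^{2,1}\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Pull $E$ back to $H$, and form
\[
Q:=\colim_\alpha\ \mathrm{cofibre}\,(E\to p_{\alpha*}p_\alpha^*E)/r\ \in\SH(H).
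\]
The global sections of $Q$ form the fibre of $s^*$, reduced modulo $r$. It
suffices to show that $Q=0$, for every $r$.

We show that $Q$ vanishes on $\Spec\cO_{H,x}$, by induction on the codimension
of $x$. It vanishes off the closed point by the inductive hypothesis. By
localisation, it remains to show that $i^!Q=0$, where $i$ is the inclusion of
that point. The functor $i^!$ commutes with colimits, and with
$p_{\alpha*}p_\alpha^*$ because $p_\alpha$ is smooth. Hence
$i^!Q=\Theta\wedge i^!E$, which is zero by Lemma \ref{theta}.
\end{proof}

\section{The motivic homotopy type of $BG$}
\para{Cellular spaces.} Let $\cC$ be the smallest class of pointed motivic spaces
which contains $S^{4,2}\wedge Y_+$ for all smooth $Y$, and is closed under
colimits and cofibre extensions. It is called $O(S^{4,2})$ in \cite{ABH}. Its
members are simply connected. It is stable under smash product with any pointed
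space, and contains the Thom spaces of vector bundles of rank at least $2$ over
smooth varieties. We need the following result.

\begin{theorem}[{\cite[\S4.1]{ABH}}; see also {\cite[\S2.3]{Ma}}]\label{tower}
Every $\cX\in\cC$ maps to a tower $\cdots\to\cX_1\to\cX_0=*$ of connected
nilpotent motivic spaces, with the following properties. The connectivity of
$\cX\to\cX_n$ tends to infinity. Each $\cX_{n+1}$ is the fibre of a map
$\cX_n\to\Omega^\infty E_n$, where $E_n\in\SH(\bC)$ and $\Omega^\infty E_n$ is
connected.\qed
\end{theorem}

Rationalisation of connected nilpotent motivic spaces rationalises the homotopy
sheaves and preserves fibre sequences \cite{AFH}. So $\cX_\bQ$ has a tower of the
same kind, with the spectra $E_n\otimes\bQ$.

\begin{lemma}\label{cell}
$BG\in\cC$.
\end{lemma}
\begin{proof}
The skeleta of the bar construction have quotients $(\Sigma G)^{\wedge n}$, so it
suffices to show that $\Sigma G\in\cC$.

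Choose a Borel subgroup $B$, a maximal torus $T\subset B$ and the opposite
unipotent subgroup $N^-$. Let $P_i\supset B$ be the minimal parabolics, with Levi
factors $L_i$. The open set $G^\circ=\bigcup_iN^-P_i$ is the union of the cells
$N^-wB$ of codimension at most $1$. Adding the other cells one at a time, we find
from purity that $G/G^\circ\in\cC$.

Any two of the open sets $N^-P_i$ meet in $N^-B$, and the inclusions
$T\subset N^-B$ and $L_i\subset N^-P_i$ are $\bA^1$-equivalences. So $G^\circ$ is
the homotopy colimit of the diagram formed by the $\ell$ maps $T\to L_i$. Since
$G$ is simply connected, the simple co-roots identify $T$ with $\bG_m^\ell$. As a
map of varieties, $T\to L_i$ is then the inclusion $\bG_m\subset\SL_2$ in the
$i$th factor and the identity in the others. The diagram thus depends only on
$\ell$, and $G^\circ\simeq G_1^\circ$, where $G_1=\SL_2^\ell$.

As $\SL_2\simeq S^{3,2}$, the space $\Sigma G_1$ is a wedge of spheres in $\cC$.
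The cofibre sequence $G_1/G_1^\circ\to\Sigma G_1^\circ\to\Sigma G_1$ shows that
$\Sigma G^\circ\in\cC$. The sequence
$\Sigma G^\circ\to\Sigma G\to\Sigma(G/G^\circ)$ completes the proof.
\end{proof}

The Chern character components $c_i:=\ch_{d_i}(\rho_i)$ define a map to a product
of motivic Eilenberg--MacLane spaces,
\[
c:BG\longrightarrow\cK:=\prod\nolimits_iK(\bQ(d_i),2d_i).
\]
For $\SL_n$, the rational homotopy type was found in \cite{AFH}.

\begin{proposition}\label{rational}
The map $c$ induces an equivalence $BG_\bQ\simeq\cK$.
\end{proposition}
\begin{proof}
Motives and Chow rings have rational coefficients in this proof. Call a motive
\textit{pure} if it is a sum of objects $\bQ(j)[2j]$, finitely many for each $j$.
Summands of pure motives are pure, and a map of pure motives which is bijective on
Chow groups is an isomorphism.

The Chow ring of $BT\simeq BB$ surjects onto that of $G/B$. The Leray--Hirsch
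argument gives $M(BT)\cong M(BG)\otimes M(G/B)$. So $M(BG)$ is pure, and its Chow
ring is a subring of that of $BT$, with Hilbert series $\prod(1-t^{d_i})^{-1}$.
This ring contains the algebraically independent classes $c_i$, so it is
$\bQ[c_1,\dots,c_\ell]$.

For the stable group, the Chern character identifies $B\SL_\bQ$ with
$\prod_{d\ge2}K(\bQ(d),2d)$ \cite{Ri}. The motive of $B\SL$ is pure, with Chow
ring $\bQ[\ch_2,\ch_3,\dots]$. The retraction onto the $d$th factor fixes $\ch_d$
and kills the other generators. That factor therefore has a pure motive, with
Chow ring $\bQ[\ch_d]$. It follows that $BG_\bQ\to\cK$ is an isomorphism on
motives.

Over $\bC$, rational $\bP^1$-spectra are the same as rational motives \cite{CD}.
So $BG_\bQ\to\cK$ induces an equivalence on maps into $\Omega^\infty E$, for any
rational spectrum $E$, and hence on maps into iterated limits of such spaces.
Both $\cK$ and $BG_\bQ$ are limits of this kind, the second by Theorem
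\ref{tower} and Lemma \ref{cell}. Yoneda's lemma gives the result.
\end{proof}

\begin{theorem}\label{split}
In the setting of \eqref{disc}, let $\cN$ be the fibre of
$s^*:\cK(D)\to\cK(H)$. The maps $s^*$ and $c-p^*s^*c$ give an equivalence
\[
BG(D)\simeq BG(H)\times\cN .
\]
\end{theorem}
\begin{proof}
For a connected nilpotent motivic space $\cX$, consider the square
\[
\begin{array}{ccc}
\cX(D)&\longrightarrow&\cX_\bQ(D)\\
\downarrow&&\downarrow\\
\cX(H)&\longrightarrow&\cX_\bQ(H).
\end{array}
\]
It is homotopy cartesian for $\cX=\Omega^\infty E$. Indeed, the corresponding
square of spectra is so: the map between its vertical fibres is rationalisation,
which is an equivalence by Theorem \ref{rigid}. Taking fibres, we find by
induction that the square is cartesian for each stage $\cX_n$ in the tower of
$BG$.

The varieties which approximate $D$ and $H$ have Nisnevich cohomological
dimension at most $N+1$. The square for $BG$ therefore maps to that for $\cX_n$
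with connectivity tending to infinity, and is cartesian as well. Finally,
$BG_\bQ=\cK$, and $p^*$ splits $\cK(D)$ as $\cK(H)\times\cN$.
\end{proof}

\section{Proof of Theorem \ref{A}}
Condition (ii) implies (iii), because $g$ is defined over a finitely generated
subalgebra and can be lifted to a polynomial ring, of which only finitely many
variables are used. Clearly (iii) implies (i). Elementary matrices lift along any
surjection, and a lift $\tilde g$ of $g\in U(R)$ can be moved into $U(R')$ by
multiplying it by $\tilde g(0)^{-1}$. So elementary $g$ satisfy (ii).

All our functors commute with filtered colimits, so in the remaining assertions
we may assume that $R=P/I$, as in \eqref{disc}. To prove (ii), it then suffices
to lift $g$ to $P$.

\para{Translation to the disc.}\label{translate}
We use the affine representability theorems of Asok, Hoyois and Wendt
\cite[\S4]{AHW}. For a smooth affine variety $Y$, the set $\pi_0BG(Y)$ classifies
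the Nisnevich-locally trivial $G$-bundles. At the trivial bundle, $\pi_1BG(Y)$ is
the group $[Y,G]$ of morphisms $Y\to G$ modulo polynomial homotopy. These
statements pass to the limits $D$ and $H$. Further,
\[
\pi_j\cK(Y)=\bigoplus\nolimits_iH^{2d_i-j}(Y;\bQ(d_i))
=\bigoplus\nolimits_iK_j(Y)_\bQ^{(d_i)},
\]
and $c$ sends a bundle, or a map to $G$, to the weight $d_i$ components of its
images under the $\rho_i$.

The two members of a henselian pair have the same $K_0$ and the same $SK_1$, and
$SK_1$ contains all Adams weights $d\ge2$ of $K_1$. Restriction to $R[z]$
therefore identifies $\pi_1\cN$ with the target of $\kappa$. Theorem \ref{split}
gives an isomorphism
\begin{equation}\label{pi1}
\ker\bigl([D,G]\to[H,G]\bigr)\xrightarrow{\ \sim\ }
\bigoplus\nolimits_iNK_1^{(d_i)}(R).
\end{equation}
A class on the left is represented by a morphism $\tilde g:D\to G$. After
multiplying by $(\tilde g\circ s\circ p)^{-1}$, we may assume that
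$\tilde g\circ s=1$. Then $\tilde g$ restricts to some $g\in U(R)$, and its image
under \eqref{pi1} is $\kappa(g)$. Thus $\kappa$ is surjective. Conversely, every
$g\in U(R)$ arises in this way, because maps to the smooth affine variety $G$ lift
along henselian pairs.

\para{Rank at least two.} If $\kappa(g)=0$, then \eqref{pi1} shows that $\tilde g$
is polynomially homotopic to $1$. The homotopy is defined on one of the smooth
affine varieties approximating $D$. There $K_1^G$ is homotopy invariant
\cite{St}, so $\tilde g$ is elementary. Hence so is $g$.

\para{Rank one.} Let $G=\SL_2$ and $\kappa(g)=0$. The tautological class in
$K_1(\SL_2)_\bQ$ has pure weight $2$, since $\SL_2\simeq S^{3,2}$. So the class
$[g]$ equals $\kappa(g)$, and vanishes in $K_1(R[z])$.

The algebra $R_1=P\times_RP$ is finitely generated. Milnor patching by $g$ gives
an $\SL_2$-bundle $\mathcal E$ over $R_1[z]$, trivial at $z=0$. Its reduced class
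in $K_0$ is the Mayer--Vietoris boundary of $[g]$, and is zero. Form
$D_1\to H_1$ from $R_1$ as in \eqref{disc}. Projective modules and their
isomorphisms lift along henselian pairs. So $\mathcal E$ lifts to an
$\SL_2$-bundle on $D_1$ which is stably trivial, and trivial on $H_1$. By Theorem
\ref{split} and \eqref{translate}, the lift is trivial. Hence so is $\mathcal E$.
This means that $g\equiv g_1g_2^{-1}$ modulo $I$, with $g_1,g_2\in\SL_2(P[z])$,
and $g$ lifts to $P$.\qed

\part{Local Hodge theory}
The Du Bois complexes $\uO^p$ \cite{DB} are the substitutes for $\Omega^p$ which
satisfy Hodge decomposition on singular projective varieties. Their cohomology is
the cdh cohomology of $\Omega^p$, and can be computed on smooth proper
hyper-coverings \cite{HJ}. The proof of singularity in \cite{FGT} shows that
$\Omega^p\to\uO^p$ cannot be a quasi-isomorphism on $X$ for all $p$. We now
compute the difference. Forms in this chapter are taken over $\bC$, unless
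otherwise stated.

\section{The Du Bois complex of the big cell}
\para{The Dolbeault generators.}\label{dolb}
We recall Theorem C of \cite{FGT}, a consequence of the strong Macdonald theorem.
The sum of the weight spaces in $H^\bullet(X;\Omega^\bullet)$ is a free
graded-commutative algebra. For each exponent $m=m_i$, it has one generator of
every weight $n\ge0$ in $H^m(\Omega^m)$, and one of every weight $n\ge1$ in
$H^m(\Omega^{m+1})$. Let $V$ be the span of the generators of positive weight.

In that statement, $\Omega^p$ is an exterior power of the cotangent pro-bundle.
It agrees with the inverse limit of the K\"ahler forms on the $X_a$, since for
$p=1$ both describe first-order deformations of maps to $X$.

Define $H^q(U;\uO^p)$ as the sum over $n$ of the inverse limits of the weight $n$
parts of $H^q(U_a;\uO^p)$. Define $\Omega^p(U)$ in the same way. Only a finite
infinitesimal neighbourhood of $1$ contributes to each weight of the latter. So
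$\Omega^\bullet(U)$ has the character of the algebra of polynomial forms on
$z\,\mathrm{Lie}(G)[z]$.

\begin{maintheorem}\label{C}
$H^\bullet(U;\uO^\bullet)$ is a free graded-commutative algebra over
$\Omega^\bullet(U)$. For each exponent $m=m_1,\dots,m_\ell$ and each $n\ge1$, it
has two generators of weight $n$, which lie in
\[
H^{m-1}(U;\uO^m)\qquad\text{and}\qquad H^{m-1}(U;\uO^{m+1}).
\]
\end{maintheorem}

\begin{remark}
(i) There is no discrepancy for $p=0$. The exponent $m=1$ gives $1$-forms and
$2$-forms which are defined compatibly on all smooth varieties mapping to $U$, but
which do not come from K\"ahler forms on $U$.

(ii) The first family of generators has the degrees and weights of the
obstructions \eqref{chww}. We expect that the classes $\kappa_i$ of the universal
loop give these generators, but we neither prove nor use this.
\end{remark}

\section{Proof of Theorem \ref{C}}
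\para{Two cohomology theories.}\label{two}
For a scheme $Y$ of finite type with a $\bC^\times$-action, set
\[
A(Y):=\bigoplus\nolimits_pR\Gamma(Y;\Omega^p)[-p],\qquad
\uA(Y):=\bigoplus\nolimits_pR\Gamma(Y;\uO^p)[-p].
\]
These are commutative dg algebras, graded further by $p$ and by the weight $n$.
The natural map $A\to\uA$ is a quasi-isomorphism on smooth schemes. Both theories
satisfy the K\"unneth formula. They also satisfy \'etale descent, and hence smooth
descent. We extend them to ind-schemes and stacks with $\bC^\times$-action by
homotopy limits, taken separately for each $(p,n)$. Below, $F$ denotes either
theory, a subscript denotes the weight, and all tensor products are derived.

Call a complex \textit{small} if its cohomology vanishes in negative weights and
is finite-dimensional for each $(p,n)$. We know the following.
\begin{enumerate}\itemsep0ex
\item[(a)] $F(U)$ has non-negative weights and $F(U)_0=\bC$, because the action
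contracts each $U_a$ to a point. Also, $A(U)=\Omega^\bullet(U)$ is small.
\item[(b)] $A(X)$ is small, by \eqref{dolb}.
\item[(c)] $\uA(X)$ is small and lies in weight $0$. Indeed, the cohomology of
$\uA(X_a)$ is the Hodge-graded of $H^\bullet(X_a;\bC)$ \cite{DB}. This has type
$(p,p)$, stabilises in each degree, and carries the trivial action.
\end{enumerate}

\para{A smooth quotient.} Let $\frM$ be the stack of $G$-bundles on $\bP^1$ with a
frame at $z=0$. It is smooth, so
\begin{equation}\label{agree}
A(\frM)\simeq\uA(\frM).
\end{equation}
By uniformisation \cite{DS}, $X\to\frM$ is an \'etale-locally trivial $U$-torsor.
Its fibre through the base-point is the big cell. Descent gives
\begin{equation}\label{descent}
F(\frM)\simeq\Tot F(U^\bullet\times X).
\end{equation}

\begin{lemma}\label{small}
$F(U)$ and $F(\frM)$ are small, and
$F(U^k\times X)\simeq F(U)^{\otimes k}\otimes F(X)$.
\end{lemma}
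\begin{proof}
The complexes $F(U_a^k\times X_b)$ have finite-dimensional cohomology for each
$(p,n)$. Let $F'$ denote the colimit of their graded duals, so that $F$ is the
graded dual of $F'$. The K\"unneth formula passes to these colimits. Thus $F'(U)$
is an augmented algebra, $F'(X)$ is a module over it, and \eqref{descent} says
that $F(\frM)$ is dual to the bar complex $\bC\otimes_{F'(U)}F'(X)$.

By (a)--(c), the normalised bar complex has length at most $n$ in weight $n$.
Taking $F=A$ shows that $A(\frM)$ is small, and so is $\uA(\frM)$, by
\eqref{agree}.

Now take $F=\uA$. The module $F'(X)$ lies in a single weight, so $F'(U)$ acts on
it through the augmentation. The bar complex is then
$(\bC\otimes_{F'(U)}\bC)\otimes F'(X)$, and its first factor must have
finite-dimensional homology for each $(p,n)$. The weight $n$ part of this factor
is an iterated extension of $F'(U)_n[1]$ and of finitely many tensor products of
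lower weight pieces. Induction on $n$ shows that $\uA(U)$ is small. We may now
dualise the K\"unneth formula for $F'$.
\end{proof}

It follows that $F(U)$ is a Hopf algebra and $F(X)$ a co-module over it, with
derived invariants $F(\frM)$. In particular,
\begin{equation}\label{wtzero}
F(\frM)_0\simeq F(X)_0 .
\end{equation}
The next lemma is an Eilenberg--Moore formula. Positivity of the weights ensures
its convergence.

\begin{lemma}\label{EM}
Restriction to the big cell gives a quasi-isomorphism of algebras
$F(X)\otimes_{F(\frM)}\bC\to F(U)$.
\end{lemma}
\begin{proof}
For a small $F(U)$-co-module $L$, let $\Gamma(L)$ be the derived invariants in
$F(X)\otimes L$. This is an $F(\frM)$-module, and evaluation at the base-point
gives a natural map
\[
\varepsilon_L:\Gamma(L)\otimes_{F(\frM)}\bC\longrightarrow L.
\]
If $L$ lies in a single weight, the co-action is trivial by (a). Then
$\Gamma(L)=F(\frM)\otimes L$, and $\varepsilon_L$ is a quasi-isomorphism.

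In general, the part $L_{\le n}$ of weight at most $n$ is a sub-co-module, and is
a finite extension of co-modules of the previous kind. Both sides of
$\varepsilon_L$ are exact in $L$, and both send $L/L_{\le n}$ to a complex of
weights greater than $n$. So $\varepsilon_L$ is a quasi-isomorphism in weights at
most $n$, for every $n$. For the regular co-module $L=F(U)$, we have
$\Gamma(L)=F(X)$, and $\varepsilon_L$ is the restriction map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \eqref{agree}, \eqref{wtzero} and (c), the map $A(X)_0\to\uA(X)$ is a
quasi-isomorphism. Choose co-cycles representing a basis of $V$. They define a map
from the free graded-commutative algebra $\Sym V$ to $A(X)$, and by \eqref{dolb},
\[
A(X)\simeq A(X)_0\otimes\Sym V .
\]
The space $V$ has positive weights, so it maps to zero in $\uA(X)$. We obtain a
quasi-isomorphism of $A(\frM)$-algebras
\[
A(X)\otimes_{\Sym V}\bC\xrightarrow{\ \sim\ }\uA(X).
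\]
Tensor this with $\bC$ over $A(\frM)\simeq\uA(\frM)$, and apply Lemma \ref{EM} to
both theories. The result is
\[
A(U)\otimes_{\Sym V}\bC\simeq\uA(U).
\]
The classes in $V$ have sheaf cohomology degree $m\ge1$, whereas the $U_a$ are
affine. So $V$ maps to zero in the cohomology of $A(U)$, and $\Sym V\to A(U)$ is
homotopic to the augmentation. Koszul's resolution of $\bC$ now gives
$\uA(U)\simeq A(U)\otimes\Sym(V[1])$. The shift lowers the sheaf cohomology degree
of each generator from $m$ to $m-1$.
\end{proof}

\section{Applications}
\para{The correction factor.} Taking Euler characteristics in Theorem \ref{C}
gives
\[
\sum_{p,q,n}(-1)^q(-t)^pw^n\dim H^q(U;\uO^p)_n=
\prod_{n\ge1}\left(\frac{1-tw^n}{1-w^n}\right)^{\dim G}\cdot\
\prod_{i=1}^\ell\prod_{n\ge1}\frac{1-t^{m_i}w^n}{1-t^{m_i+1}w^n}.
\]
The first product counts K\"ahler forms, and would be the whole answer if $X$ were
smooth. The second is the product which, for simply laced $G$, corrects the naive
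affine Gindikin--Karpelevich formula \cite{BFK}. It is thus a local invariant of
the singularity of $X$.

\para{Independence of the obstructions.} None of the $\ell$ conditions in Theorem
\ref{B} follows from the others. By part (iii) of that theorem, it suffices to
find, for each exponent $m$, a finitely generated $R$ with
$NK_1^{(m+1)}(R)\ne0$. For $m=1$, take $R=\bC[u^2,u^3]$, as in Remark
\ref{examples}. For $m\ge2$, Theorem \ref{C} provides an $a$ with
$H^{m-1}(U_a;\uO^m)\neq0$. The variety $U_a$ has a smooth cdh hyper-covering
defined over $\bQ$, on which the forms over $\bC$ are a direct summand of the
forms over $\bQ$. By \eqref{chww}, we can take $R=\cO(U_a)$.

\end{document}
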